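\documentclass[12pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\cB}{\mathcal{B}}
\newcommand*{\cE}{\mathcal{E}}
\newcommand*{\cG}{\mathcal{G}}
\newcommand*{\cN}{\mathcal{N}}
\newcommand*{\cX}{\mathcal{X}}
\newcommand*{\rt}{\mathrm{root}}

\title{Hypergraphs with many maximum independent sets\\ and optimal monotone formulas for Majority}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

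\begin{abstract}
Denote by $i_k(n,s)$ the largest number of independent $s$-sets in an $n$-vertex $k$-uniform hypergraph with independence number $s$. We prove that $i_k(n,s)=e^{-\Theta(s/k)}\binom ns$ whenever $2k\le s<(1-1/k)n$. Disjoint cliques, which are extremal for graphs, miss this by a factor of $\log k$ in the exponent when $s\le n/2$.

We also show that for every $d\ge2$, Majority on $n$ variables has a monotone formula of depth $d$ and size $2^{O(n^{1/(d-1)})}$. This matches Boppana's lower bound from 1986 at every depth. At depth three it answers a question of Gurumukhani, Kleber, Paturi, Rosin, Saks and Talebanfard.

The key ingredient is a family containing half of all subsets of $[n]$, relative to which the size of \emph{every} set is certified, up to an error independent of $n$, by a subset of at most $\varepsilon n$ elements.
\end{abstract}

\section{Introduction}

Bounds on the number of maximal independent sets are a basic tool for counting maximal discrete structures. Moon and Moser~\cite{MM} proved that an $n$-vertex graph has at most $3^{n/3}$ maximal independent sets, and Hujter and Tuza~\cite{HT} lowered this to $2^{n/2}$ for triangle-free graphs. Recently, Balogh, Garcia, Liu and Yang~\cite{BGLY} found the maximum for each value of the matching number, and applied it to maximal sum-free sets in Abelian groups. In all these results, the extremal graphs are disjoint unions of small pieces. Likewise, by Zykov's theorem~\cite{Zykov}, disjoint cliques have the most maximum independent sets among graphs of given order and independence number. This paper is about the corresponding problem for hypergraphs; it makes no claim about sum-free sets.

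A \emph{$k$-graph} is a $k$-uniform hypergraph, and a vertex set is \emph{independent} if it contains no edge. Disjoint copies of the clique $K_{2k-1}^{(k)}$ give $2^{(1-\Theta(\log k/k))n}$ maximal independent sets, all of maximum size; see Tomescu~\cite{Tomescu} and~\cite{CCGK,LT}. The general upper bound is $(2-1/k)^nn^{O(1)}$, due to Fomin, Gaspers, Lokshtanov and Saurabh~\cite{FGLS}.

Denote by $i_k(n,s)$ the largest number of independent $s$-sets in an $n$-vertex $k$-graph with independence number $s$, and let $\pi_k(s)\coloneqq\lim_{n\to\infty} i_k(n,s)/\binom ns$. Passing to complements, $\pi_k(s)$ is the largest density of $K_s^{(k)}$ in a large $K_{s+1}^{(k)}$-free $k$-graph. The case $s=k$ is Tur\'an's problem. For larger $s$, Bodn\'ar~\cite{Bodnar} obtained the following bounds, where the lower one again comes from disjoint cliques.

\begin{theorem}[\cite{Bodnar}]\label{thm:bodnar}
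If $s\ge k\ge2$ and $k-1$ divides $s$, then $e^{-O(s\log k/k)}\le\pi_k(s)\le e^{-(s+1-k)/k}$.
\end{theorem}

Our first result shows that the logarithm can be removed, for all $n$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for $n\ge s\ge k\ge2$.
\begin{enumerate}[label=(\roman*)]
\item If $s\ge(1-1/k)n$, then $i_k(n,s)=k^{n-s}$.
\item If $2k\le s<(1-1/k)n$, then
\[
e^{-Cs/k}\binom ns\le i_k(n,s)\le e^{-s/(10k)}\binom ns.
\]
\end{enumerate}
In particular, $\pi_k(s)=e^{-\Theta(s/k)}$ for all $s\ge2k$.
\end{theorem}

Part (i) is folklore, and the upper bound in (ii) is a short argument in the spirit of Paturi, Pudl\'ak and Zane~\cite{PPZ}. The new part is the construction. With $s=\lfloor n/2\rfloor$, it shows that the bound of~\cite{FGLS} has the right form $2^{(1-\Theta(1/k))n}$ even if only sets of maximum size are counted.

Maximum independent sets are closely tied to circuit complexity. A \emph{threshold function} tests whether at least $j$ of $n$ Boolean variables are true, and \emph{Majority} is the case $j=\lceil n/2\rceil$. A \emph{monotone} circuit has AND and OR gates of unbounded fan-in and no negations. Boppana~\cite{Boppana} proved that monotone circuits of depth $d$ for Majority have size $2^{\Omega_d(n^{1/(d-1)})}$, and H\aa stad~\cite{Hastad} obtained this bound for circuits with negations. The classical construction (see~\cite{Boppana,KPPY}) guesses the number of ones in each of several blocks, just as disjoint cliques do. Its exponent is larger by the factor $(\log n)^{1-1/(d-1)}$.

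The factor was conjectured to be necessary at depth three; see~\cite{GPPST,GKPRST}. Lecomte and Ramakrishnan~\cite{LR} recently removed it at every depth, using negations in an essential way. Gurumukhani, Kleber, Paturi, Rosin, Saks and Talebanfard~\cite{GKPRST} then pointed out that the monotone problem is open, and raised the following possibility.

\begin{question}[\cite{GKPRST}]\label{q}
If Majority is a disjunction of monotone $k$-CNFs, must there be $2^{\Omega(n\log k/k)}$ of them?
\end{question}

Our construction shows that $n2^{O(n/k)}$ of them suffice (Corollary~\ref{cor:cnf}), so the answer is negative. Our second result goes further and determines the monotone complexity of Majority at every depth.

\begin{theorem}\label{thm:depth}
For every $d\ge2$ there is a constant $C_d$ such that every threshold function of $n$ variables has a monotone formula of depth $d$ and size at most $2^{C_dn^{1/(d-1)}}$. Consequently, the smallest monotone circuit of depth $d$ for Majority has size $2^{\Theta_d(n^{1/(d-1)})}$.
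\end{theorem}

Both theorems rest on the next statement and a generalization of it. Throughout, an assertion about a random object that does not mention probability is meant to hold for every outcome.

\begin{theorem}\label{thm:certify}
For every sufficiently small $\alpha>0$ and $n\ge n_0(\alpha)$, there is a random family $\cG$ of subsets of $[n]$, containing any given set with probability at least $1/2$, with the following property. Every $Y\subseteq[n]$ has a subset $A$ with $|A|\le10\alpha n$ such that
\[
|X|\ge|Y|-\alpha^{-8}\qquad\text{for all }X\in\cG\text{ with }A\subseteq X.
\]
\end{theorem}

Randomly chosen certificates achieve a constant error for \emph{most} $Y$. This is the sharp threshold of Talagrand's random DNF~\cite{Talagrand}, which also underlies circuits for approximate Majority~\cite{Amano,OW}. A union bound, as in Rogers' covering theorem~\cite{Rogers}, reaches every $Y$ at the price of an error of order $\log n$. We reduce the error to a constant in stages. If it is at most $\delta$, then each part of $Y$ can be placed just below a member of $\cG$, and for such sets we build certificates with error $O_\alpha(\log^2\delta)$. Pikhurko~\cite{Pikhurko} removed a logarithm from Tur\'an systems by a different recursion. To pass from approximate to exact counting we guess the sizes of blocks only modulo small numbers. The idea of comparing shifted block sizes, instead of fixing them, appears in~\cite{LR}. We have not tried to optimize any constants.

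\paragraph{Organization.} Section~\ref{sec:certify} contains the proof of Theorem~\ref{thm:certify}, and Section~\ref{sec:exact} turns approximate tests into exact ones. We deduce Theorem~\ref{thm:main} in Section~\ref{sec:hyper} and Theorem~\ref{thm:depth} in Section~\ref{sec:depth}. We write $\log$ for $\log_2$.

\section{Certificates with constant error}\label{sec:certify}

For the induction on depth we need Theorem~\ref{thm:certify} with the bits replaced by more general objects.

\begin{defn}\label{def:gauge}
An \emph{atom} is a finite set $S$ of \emph{states} with a weight function $w\colon S\to\Z_{\ge0}$. For $0<\theta,\alpha\le1$, a \emph{$(\theta,\alpha)$-gauge} on $S$ is a finite family of subsets $U\subseteq S$, with repetitions allowed, together with \emph{rates} $\nu(U)>0$ and \emph{costs} $c(y,U)\ge0$ for $y\in U$, such that every $y\in S$ satisfies
\[
\sum_{U\ni y}\nu(U)=e^{\theta w(y)}\qquad\text{and}\qquad\sum_{U\ni y}\nu(U)c(y,U)\le\alpha e^{\theta w(y)}.
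\]
A \emph{witness} for $y$ is either the set $y^\uparrow\coloneqq\{y\}\cup\{x\in S:w(x)>w(y)\}$, at cost $1$, or a member $U\ni y$ of the gauge, at cost $c(y,U)$.
\end{defn}

The basic example is $S=\{0,1\}$ with $w(y)=y$. Giving $S$ rate $1$ and cost $0$, and giving $\{1\}$ rate $e^\alpha-1$ and cost $1$, defines an $(\alpha,\alpha)$-gauge.

Let $S_1,\dots,S_N$ be atoms, each with a $(\theta,\alpha)$-gauge. Put $\Omega\coloneqq\prod_aS_a$ and $w(x)\coloneqq\sum_aw(x_a)$. A \emph{certificate} for $y\in\Omega$ is a product $Q=\prod_aQ_a$ in which each $Q_a$ is a witness for $y_a$. Its cost is the sum of the costs of the $Q_a$. A \emph{box} is a product of members of the gauges, so a box containing $y$ is a certificate for $y$.

\begin{proposition}\label{prop:certify}
There is an absolute constant $\alpha_0>0$ such that the following holds. Suppose that $\alpha\le\alpha_0$ and $N\ge(\alpha\theta)^{-4}\ln(2+\ln|\Omega|)$. Then there is a random set $\cG\subseteq\Omega$, containing any given point with probability at least $1/2$, such that every $y\in\Omega$ has a certificate $Q$ of cost at most $10\alpha N$ with
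\[
w(x)\ge w(y)-(\alpha\theta)^{-4}\qquad\text{for all }x\in Q\cap\cG.
\]
\end{proposition}

\subsection{Two lemmas}

We begin with certificates for typical points.

\begin{lemma}\label{lem:labels}
The boxes can be given random real labels $\lambda(Q)$ so that the following hold for every $y\in\Omega$ and $z\ge0$.
\begin{enumerate}[label=(\alph*)]
\item With probability at least $1-e^{-\theta z}$, every box $Q\ni y$ has $\lambda(Q)\le w(y)+z$.
\item With probability at least $1-\exp(-e^{\theta z}/2)$, some box $Q\ni y$ of cost at most $2\alpha N$ has $\lambda(Q)\ge w(y)-z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi_Q$ be independent exponential random variables with rates $\nu(Q)\coloneqq\prod_a\nu(Q_a)$, and put $\lambda(Q)\coloneqq-\theta^{-1}\ln\xi_Q$. The boxes containing $y$ have total rate $e^{\theta w(y)}$. Hence one of them has $\xi_Q<e^{-\theta(w(y)+z)}$ with probability at most $e^{-\theta z}$, which gives (a).

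The $\nu$-weighted average cost of the boxes containing $y$ is at most $\alpha N$. By Markov's inequality, those of cost at most $2\alpha N$ have total rate at least $e^{\theta w(y)}/2$. All of them have $\xi_Q>e^{-\theta(w(y)-z)}$ with probability at most $\exp(-e^{\theta z}/2)$, which gives (b).
\end{proof}

Say that $y$ is \emph{$\Delta$-certified} with respect to $\cG\subseteq\Omega$ if it has a certificate $Q$ of cost at most $8\alpha N$ such that $w(x)\ge w(y)-\Delta$ for all $x\in Q\cap\cG$. This property survives shrinking $\cG$. Write $y\preceq_\delta x$ if $x_a\in y_a^\uparrow$ for all $a$ and $w(x)\le w(y)+\delta$.

The next lemma certifies all the points just below a typical point. There may be $N^{\Theta(\delta)}$ of them, yet the error does not depend on $N$.

\begin{lemma}\label{lem:robust}
Let $\delta\in\mathbb N$ and $0<\eta<1$, and suppose that $m\coloneqq\lceil\delta/\alpha\rceil\le N$. There is a random set $\cG\subseteq\Omega$, containing any given point with probability at least $1-\eta$, such that whenever $y\preceq_\delta x$ for some $x\in\cG$, the point $y$ is $\Delta$-certified with respect to $\cG$, where
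\[
\Delta\coloneqq\frac{6}{\alpha\theta}\ln^2\frac{8m^2}{\eta}.
\]
\end{lemma}

\begin{proof}
Put
\[
B\coloneqq\frac{8m^2}\eta,\qquad z\coloneqq\frac{\ln B}\theta,\qquad D\coloneqq\lceil2z\rceil,\qquad\theta'\coloneqq\frac\alpha D,\qquad z'\coloneqq\frac{\ln B}{\theta'}.
\]
As $D\le3z$, we have $2z'\le\Delta$. Split the atoms into $m$ nonempty \emph{cells} of at most $2N/m$ atoms each. Let $x^{(i)}$ be the restriction of $x$ to cell $i$, and let $\vec w(x)\coloneqq(w(x^{(i)}))_{i\le m}$. Apply Lemma~\ref{lem:labels} inside each cell to obtain labels $\lambda_1,\dots,\lambda_m$.

We next label vectors of cell weights. Let $W\coloneqq\max_\Omega w$, and regard $\{0,\dots,W\}$ as an atom with $w(u)=u$. Give the interval $U_j\coloneqq\{j,\dots,W\}$ rate $1$ if $j=0$, and rate $e^{\theta'j}-e^{\theta'(j-1)}$ otherwise. Let $c(u,U_j)$ be $1$ if $j>\max\{u-D,0\}$, and $0$ otherwise. The average cost at $u$ is $1-e^{-\theta'\min\{u,D\}}\le\alpha$, so this is a $(\theta',\alpha)$-gauge. In the product of $m$ copies of this atom, boxes correspond to vectors $\vec\jmath$, and such a box contains $\vec u$ exactly when $\vec\jmath\le\vec u$. Let $\Lambda$ be the labels that Lemma~\ref{lem:labels} gives these boxes.

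Let $\cG$ consist of the points $x$ with the following properties, where (a) and (b) denote the events in Lemma~\ref{lem:labels}.
\begin{enumerate}[label=(G\arabic*)]
\item For every $i$, both (a) and (b) hold for $\lambda_i$ at $x^{(i)}$, with parameter $z$.
\item The event (a) holds for $\Lambda$ at $\vec w(x)$, with parameter $z'$.
\item The event (b) holds for $\Lambda$, with parameter $z'$, at every $\vec u\le\vec w(x)$ whose coordinates sum to at least $w(x)-\delta$.
\end{enumerate}
For a given $x$, (G1) fails with probability at most $m(1/B+e^{-B/2})\le3m/B$, and (G2) with probability at most $1/B$. There are at most $(m+1)^\delta\le e^{m^2}\le e^{B/8}$ vectors in (G3), so it fails with probability at most $e^{-3B/8}\le3/B$. The total is at most $7m/B\le\eta$.

Now let $y\preceq_\delta x\in\cG$ and $\vec u\coloneqq\vec w(y)$. The points $x$ and $y$ differ in at most $\delta$ atoms, hence in at most $\alpha m$ cells. By (G3) there is $\vec\jmath\le\vec u$ with $\Lambda(\vec\jmath)\ge w(y)-z'$ such that $j_i>\max\{u_i-D,0\}$ for at most $2\alpha m$ cells $i$. In the cells of these two kinds, use the witness $y_a^\uparrow$ for every atom. This costs at most $3\alpha m\cdot2N/m=6\alpha N$. In every other cell we have $y^{(i)}=x^{(i)}$, and we use the box $Q_i$ with $\lambda_i(Q_i)\ge u_i-z$ that (G1) provides for $x$. These boxes cost at most $2\alpha N$ in total.

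Let $Q$ be the resulting certificate and let $x'\in Q\cap\cG$. In the cells of the first two kinds, $w(x'^{(i)})\ge u_i\ge j_i$. In the others, (G1) for $x'$ gives $w(x'^{(i)})\ge\lambda_i(Q_i)-z\ge u_i-D$, and again $w(x'^{(i)})\ge j_i$. Thus $\vec\jmath\le\vec w(x')$, and (G2) for $x'$ yields
\[
w(x')\ge\Lambda(\vec\jmath)-z'\ge w(y)-2z'.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:certify}}

Let $L\coloneqq\lceil1/\alpha\rceil$. Split the atoms into $L$ \emph{groups} of nearly equal size, so that each has between $N/(2L)$ and $2\alpha N$ atoms. Write $x^{(\gamma)}$ for the restriction of $x$ to group $\gamma$. Put
\[
\Delta_i\coloneqq2^i\lceil(\alpha\theta)^{-2}\rceil,\qquad z\coloneqq\theta^{-1}\ln(16L+2\ln|\Omega|),
\]
and let $I\ge0$ be minimal with $\Delta_I\ge2z$. If $\alpha_0$ is small, then the hypothesis on $N$ gives $N\ge8L^3z$. For every group $\gamma$ we define random sets $\cG_{\gamma,0},\dots,\cG_{\gamma,I}$ of states of that group.

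For $\cG_{\gamma,I}$, apply Lemma~\ref{lem:labels} to the group with parameter $z$. With probability at least $1-|\Omega|\exp(-e^{\theta z}/2)\ge1-1/(8L)$, the event (b) holds at all points simultaneously. In that case let $\cG_{\gamma,I}$ be the set of points at which (a) holds, and otherwise let it be empty. A given point lies in $\cG_{\gamma,I}$ with probability at least $1-1/(4L)$. Moreover, every point is $\Delta_I$-certified with respect to $\cG_{\gamma,I}$. (When the set is empty we only need a cheap certificate, which exists by averaging.)

For $i<I$, let $\cG_{\gamma,i}$ be given by Lemma~\ref{lem:robust} with $\delta=L\Delta_{i+1}$ and $\eta=1/(L\Delta_i)$. The lemma applies, since $m\le L^2\Delta_{i+1}\le4L^2z\le N/(2L)$. For small $\alpha_0$ we have $8m^2/\eta\le32L^5\Delta_i^3\le\Delta_i^7$, so the error in the lemma is at most $294\Delta_i^{1/2}\ln^2\Delta_i\le\Delta_i$.

Let $\cG_\gamma\coloneqq\bigcap_i\cG_{\gamma,i}$ and $\cG\coloneqq\prod_\gamma\cG_\gamma$. A given point misses $\cG$ with probability at most $1/4+\sum_i1/\Delta_i\le1/2$.

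Suppose for a contradiction that some $y$ has no certificate as in the proposition. Then every certificate for $y$ of cost at most $10\alpha N$ contains a point $x\in\cG$ with $w(x)<w(y)$.

\begin{claim}
For every $0\le i\le I$ and every $\gamma$, the point $y^{(\gamma)}$ is $\Delta_i$-certified with respect to $\cG_\gamma$.
\end{claim}

\begin{poc}
We know this for $i=I$. Assume it for $i+1$, and fix $\gamma$. Use the witnesses $y_a^\uparrow$ on group $\gamma$, and certificates with error $\Delta_{i+1}$ on the other groups. The total cost is at most $2\alpha N+8\alpha N$, so this certificate contains some $x\in\cG$ with $w(x)<w(y)$. Then
\[
w(x^{(\gamma)})=w(x)-\sum_{\gamma'\ne\gamma}w(x^{(\gamma')})<w(y^{(\gamma)})+L\Delta_{i+1}.
\]
Hence $y^{(\gamma)}\preceq_{L\Delta_{i+1}}x^{(\gamma)}\in\cG_{\gamma,i}$, and Lemma~\ref{lem:robust} gives the claim for $i$.
\end{poc}

The product of the certificates for $i=0$ has cost at most $8\alpha N$ and error at most $L\Delta_0\le(\alpha\theta)^{-4}$. This contradicts the choice of $y$. \qed

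\subsection{Certificates for sets}

Theorem~\ref{thm:certify} is the case of the following corollary in which the parts are singletons and $b=1$.

\begin{corollary}\label{cor:sets}
Let $V=V_1\cup\dots\cup V_N$ be a partition, let $b\in\mathbb N$, and call a set \emph{admissible} if it has at most $b$ elements in each part. Suppose that $\alpha\le\alpha_0$ and $N\ge\alpha^{-8}\ln(2+|V|)$. There is a random family $\cG$ of admissible sets, containing any given one with probability at least $1/2$, such that every admissible $Y$ has a subset $A$ with $|A|\le10\alpha bN$ for which $A\subseteq X\in\cG$ implies $|X|\ge|Y|-\alpha^{-8}$.

Consequently, there are random families $\cE_j$, $j\in\Z$, of sets of size at most $10\alpha bN$, such that:
\begin{enumerate}[label=(\roman*)]
\item every admissible $Y$ with $|Y|\ge j$ contains a member of $\cE_j$;
\item a given admissible $X$, with probability at least $1/2$, contains no member of any $\cE_j$ with $j>|X|+\alpha^{-8}$.
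\end{enumerate}
\end{corollary}

\begin{proof}
Let the states of $S_a$ be the subsets of $V_a$ of size at most $b$, weighted by size. For each state $A_a$, give the set $\{x:x\supseteq A_a\}$ rate $(e^\alpha-1)^{|A_a|}$ and cost $|A_a|/b$. The rates at $y$ sum to $e^{\alpha|y|}$, and the average cost is $(1-e^{-\alpha})|y|/b\le\alpha$. So this is an $(\alpha,\alpha)$-gauge, and Proposition~\ref{prop:certify} applies.

Given the certificate $Q$ for $Y$, let $A$ be the union of the sets $A_a$ defining its witnesses, where $A_a\coloneqq Y\cap V_a$ for a witness of the form $y_a^\uparrow$. Then $|A|\le10\alpha bN$, and every admissible superset of $A$ lies in $Q$. Finally, let $\cE_j$ consist of the sets of size at most $10\alpha bN$ that lie in no $X\in\cG$ with $|X|<j-\alpha^{-8}$.
\end{proof}

\section{Exact tests from approximate ones}\label{sec:exact}

Let $\cX$ be a finite set. A \emph{test} is a sequence $T=(T^j)_{j\in\Z}$ of Boolean functions on $\cX$. It is \emph{sound} for a function $f\colon\cX\to\Z$ if $T^j(X)=1$ implies $f(X)\ge j$. It \emph{reaches} $z$ at $Y$ if $T^j(Y)=1$ for all $j\le z$.

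The first lemma merges tests for two quantities. Each clause uses the precise test for only one of them, and an approximate test for the other.

\begin{lemma}\label{lem:merge}
Let $M,D\in\mathbb N$, with $M$ even and $M\ge4D$. For $i=1,2$, let $f_i\le w_i$ be integer functions on $\cX$, let $T_i$ and $P_i$ be tests that are sound for $f_i$ and $w_i$ respectively, and let $r_i\in\Z$. Let $g_i(X)$ be the largest integer at most $f_i(X)$ that is congruent to $r_i$ modulo $M$. Define
\[
T^j\coloneqq\bigwedge_{i=1,2}\ \bigwedge_{\ell\equiv r_i\ (\mathrm{mod}\ M)}\Big(T_i^{\ell}\vee P_{3-i}^{\,\bar\jmath-\ell+M-D}\Big),
\]
where $\bar\jmath$ is the least integer at least $j$ that is congruent to $r_1+r_2$ modulo $M$. Then the following hold.
\begin{enumerate}[label=(\roman*)]
\item $T$ is sound for $f\coloneqq\max\{g_1+g_2,\ w_1+w_2-M/2\}$.
\item If, for $i=1,2$, the test $T_i$ reaches $g_i(Y)$ and $P_i$ reaches $w_i(Y)-D$ at $Y$, then $T$ reaches $g_1(Y)+g_2(Y)$ at $Y$.
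\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $T^j(X)=1$, and evaluate all functions at $X$. For $\ell=g_i+M>f_i$ we have $T_i^\ell=0$, so $w_{3-i}\ge\bar\jmath-g_i-D$. If $g_1+g_2\ge\bar\jmath$, we are done. Otherwise $g_1+g_2\le\bar\jmath-M$, and adding the two inequalities gives $w_1+w_2\ge\bar\jmath+M-2D\ge j+M/2$.

(ii) Evaluate all functions at $Y$. If $j\le g_1+g_2$, then $\bar\jmath\le g_1+g_2$. For $\ell\le g_i$ the first term of the clause is true. For $\ell\ge g_i+M$ the second is true, as $\bar\jmath-\ell+M-D\le g_{3-i}-D\le w_{3-i}-D$.
\end{proof}

We shall iterate this along a complete binary tree of height $H$. Write $h(v)$ for the height of a node $v$, with leaves at height $0$, and $v_1,v_2$ for the children of $v$. Fix $K\in\mathbb N$ and put
\[
D_h\coloneqq2^{K(h+1)},\qquad M_h\coloneqq2^{(K+3)(h+1)},\qquad\kappa\coloneqq4K+14.
\]
Since $\sum_{i\ge0}(i+1)2^{-i}=4$, the proper descendants $v'$ of a node of height $h$ satisfy
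\begin{equation}\label{eq:product}
\prod_{v'}2M_{h(v')}\le2^{\kappa2^h}.
\end{equation}

\begin{defn}\label{def:system}
A \emph{test system} on the tree consists of the following.
\begin{itemize}
\item Functions $w_v\colon\cX\to\Z$ with $w_v=w_{v_1}+w_{v_2}$.
\item For each leaf $v$, a test $E_v$ such that $E_v^j(X)=1$ if and only if $w_v(X)\ge j$.
\item For the non-root nodes $v$, independent random tests $P_v$ that are sound for $w_v$. We call $P_v$ \emph{accurate} at $Y$ if it reaches $w_v(Y)-D_{h(v)}$ at $Y$, and we require this to have probability at least $1/2$ for every $Y$.
\end{itemize}
A Boolean function is \emph{simple} if it is a conjunction of disjunctions, each consisting of at most one function $E_v^j$ and, for each height $h$, at most two functions $P_v^j$ with $h(v)=h$.
\end{defn}

\begin{lemma}\label{lem:exact}
Given a test system, choose $r_v$ uniformly modulo $M_{h(v)}$ for each non-root node $v$, independently of everything else. Then each node $v$ has a test $T_v$, consisting of simple functions, with the following properties.
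\begin{enumerate}[label=(\roman*)]
\item $T_v$ is sound for $w_v$. Moreover, if $T_v^j(X)=1$ and $w_v(X)=j$, then $w_{v'}(X)\equiv r_{v'}\pmod{M_{h(v')}}$ for every proper descendant $v'$ of $v$.
\item If $w_{v'}(Y)\equiv r_{v'}\pmod{M_{h(v')}}$ and $P_{v'}$ is accurate at $Y$ for every proper descendant $v'$ of $v$, then $T_v$ reaches $w_v(Y)$ at $Y$. This event has probability at least $2^{-\kappa2^{h(v)}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a leaf put $T_v\coloneqq E_v$ and $f_v\coloneqq w_v$. At a node of height $h+1$, obtain $T_v$ and $f_v$ from the children by Lemma~\ref{lem:merge}, with $M=M_h$ and $D=D_h$. By distributivity, this step adds one function of height $h$ to each disjunction, so the functions are simple.

By induction, $T_v$ is sound for $f_v\le w_v$. If $T_v^j(X)=1$ and $w_v(X)=j$, then $f_v(X)=w_v(X)$. This forces $g_1(X)+g_2(X)=w_v(X)$. Hence at both children $f_{v_i}(X)=w_{v_i}(X)\equiv r_{v_i}$, and continuing down the tree gives (i). Under the hypothesis of (ii), nothing is lost in any rounding at $Y$, so the assertion follows from Lemma~\ref{lem:merge}(ii) by induction. The probability is bounded by~\eqref{eq:product}.
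\end{proof}

\section{Maximum independent sets given independence number}\label{sec:hyper}

The lower bound in Theorem~\ref{thm:main} follows from the next statement.

\begin{theorem}\label{thm:random}
There is an absolute constant $C$ such that, for all $s\ge k\ge2$, every finite set $V$ carries a random family of sets of size at most $k$ with the following properties. Every $(s+1)$-subset of $V$ contains a member of the family, and any given $s$-subset contains no member with probability at least $e^{-Cs/k}$.
\end{theorem}

\begin{proof}
Call $p$ \emph{attainable} for $s$ if such families exist on every $V$ with $p$ in place of $e^{-Cs/k}$. Suppose that $s=\sum_is_i$ and that $p_i$ is attainable for $s_i$. Put each vertex into part $i$ with probability $s_i/s$, independently, and use the family for $s_i$ on part $i$. An $(s+1)$-set has more than $s_i$ vertices in some part $i$. An $s$-set has exactly $s_i$ vertices in each part with probability
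\[
\frac{s!}{s^s}\prod_i\frac{s_i^{s_i}}{s_i!}\ge\prod_i\frac1{e\sqrt{s_i}}.
\]
So $\prod_ip_i/(e\sqrt{s_i})$ is attainable for $s$. The family of all pairs attains $1$ for $s_i=1$. Hence $e^{-s}$ is attainable for $s$, and we may assume that $k$ is large. If $s>3k\ln k$, we can take all $s_i$ between $k\ln k$ and $3k\ln k$, and then $e\sqrt{s_i}\le e^{s_i/k}$. Thus we may also assume that $k\le s\le3k\ln k$.

Let $b\coloneqq\lfloor\sqrt k\rfloor$ and $N_0\coloneqq\lfloor\sqrt k/2\rfloor$, and let $H$ be minimal with $2^HN_0b\ge2s$. Then $2^H=O(s/k)=O(\log k)$. Attach $N_0$ \emph{buckets} to each leaf of the tree of height $H$, each bucket consisting of $k^3$ \emph{slots}. Let $W_v$ be the set of slots below $v$. Let $\cX$ consist of the sets of slots with at most $b$ elements in each bucket, and put $w_v(X)\coloneqq-|X\cap W_v|$.

Say that a function on $\cX$ has \emph{rank} at most $\rho$ if it has the form ``$X$ contains no member of $\cE$'' for a family $\cE$ of sets of size at most $\rho$. A conjunction takes the maximum of the rank bounds, and a disjunction adds them. The functions $E_v^j$ have rank at most $N_0b\le k/2$.

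Fix $a_0\in\mathbb N$ with $2^{-a_0}\le\min\{\alpha_0,1/40\}$. For a node $v$ of height $h$, apply Corollary~\ref{cor:sets} to the $2^hN_0$ buckets of $W_v$ with $\alpha=2^{-2h-a_0}$. Its hypothesis holds because $\alpha^{-8}\ln(2+|W_v|)=(\log k)^{O(1)}$. Let $P_v^j(X)=1$ if and only if $X\cap W_v$ contains no member of $\cE_{1-j}$. By parts (i) and (ii) of the corollary, this defines a test system with $K=8a_0$. The rank of $P_v^j$ is at most $10\alpha b2^hN_0\le2^{-h}k/8$. Therefore every simple function has rank at most $k$.

Let $\cE$ be the family describing $T_\rt^{-s}$ from Lemma~\ref{lem:exact}, together with all $(b+1)$-subsets of buckets. Every set of $s+1$ slots contains a member of $\cE$. A given $s$-set in $\cX$ contains none with probability at least $2^{-\kappa2^H}$.

Finally, send the vertices of $V$ to independent uniform slots. Our family consists of the pairs sent to the same slot and the sets sent injectively onto a member of $\cE$. Every $(s+1)$-set contains one of these. A given $s$-set has a collision with probability at most $s^2/k^3=o(1)$. It sends at most $b/2$ vertices to each bucket on average, so by Chernoff's bound some bucket receives more than $b$ of them with probability at most $2^HN_0e^{-b/6}=o(1)$. Hence $2^{-1-\kappa2^H}=e^{-O(s/k)}$ is attainable.
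\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\tau\coloneqq n-s$. The complements of the maximum independent sets are the transversals of minimum size $\tau$. Branching $\tau$ times on an edge that has not yet been hit shows that there are at most $k^\tau$ of them. If $k\tau\le n$, then $\tau$ disjoint edges attain this bound, which proves (i).

For the lower bound in (ii), fix an outcome in Theorem~\ref{thm:random} for which at least $e^{-Cs/k}\binom ns$ of the $s$-sets contain no member. Take as edges all $k$-sets that contain a member.

For the upper bound, build an independent set greedily, at each step adding a uniformly random vertex among those that can be added. Let $I$ be an independent set of the maximum size $s$, and order it uniformly at random. Let $a_j\le j+\tau$ be the number of vertices that can be added to the first $s-j$ vertices of $I$. The process ends at $I$ with probability $s!\,\mathbb E\prod_{j=1}^sa_j^{-1}$, which by convexity is at least $s!\prod_j(\mathbb Ea_j)^{-1}$.

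Each vertex outside $I$ forms an edge with some $k-1$ vertices of $I$. It can be added only if one of them is among the last $j$, which has probability at most $jk/s$. For $j\le s/(2k)\le\tau/2$, this gives $\mathbb Ea_j\le j+\tau/2\le\frac23(j+\tau)$. So the process ends at $I$ with probability at least
\[
(3/2)^{\lfloor s/(2k)\rfloor}\binom ns^{-1}\ge e^{s/(10k)}\binom ns^{-1}.
\]
These events are disjoint for different $I$, and the bound follows.
\end{proof}

\begin{corollary}\label{cor:cnf}
For every $k\ge2$, each threshold function of $n$ variables is a disjunction of at most $n2^{O(n/k)}$ monotone $k$-CNFs.
\end{corollary}

\begin{proof}
Let the threshold be $n-s$. If $s<k$, one CNF suffices. Otherwise take the family in Theorem~\ref{thm:random} as the set of clauses. This CNF rejects every input with fewer than $n-s$ ones, and accepts a given input with $n-s$ ones with probability at least $e^{-Cs/k}$. With positive probability, $\lceil ne^{Cs/k}\rceil$ independent copies accept all such inputs between them.
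\end{proof}

\section{Monotone formulas of every depth}\label{sec:depth}

We identify an input with its set of true variables. A $\Pi_1$-formula is a conjunction of variables and constants, and a $\Sigma_1$-formula is a disjunction of them. A $\Pi_{d+1}$-formula is a conjunction of $\Sigma_d$-formulas, and a $\Sigma_{d+1}$-formula is a disjunction of $\Pi_d$-formulas. The size of a formula is its number of gates and leaves. We prove the following by induction on $d$.

\begin{proposition}\label{prop:induction}
For every $d\ge1$ there is an integer $K\ge2$ such that the following hold whenever $t$ is a sufficiently large power of $2$. Here a \emph{term} is a $\Pi_d$-formula of size at most $2^{Kt}$.
\begin{enumerate}[label=(\roman*)]
\item Every threshold function of $t^d$ variables is a disjunction of at most $2^{Kt}$ terms.
\item Let $h\ge0$ be an integer with $2^{Kh}\le t$. There are random functions $R_j$, $j\in\Z$, of $2^ht^d$ variables, each a disjunction of at most $2^{Kt/2^h}$ terms, such that $R_j(Y)=1$ whenever $|Y|\ge j$. Moreover, for every $X$, with probability at least $1/2$ we have $R_j(X)=0$ for all $j>|X|+2^{K(h+1)}$.
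\end{enumerate}
\end{proposition}

Theorem~\ref{thm:depth} follows from (i) for $d-1$: take $t$ minimal with $t^{d-1}\ge n$, and set the extra variables to $0$.

For $d=1$, part (i) is trivial. For (ii), apply Corollary~\ref{cor:sets} to $N=2^ht$ singletons, with $b=1$ and $\alpha=2^{-4h-a_0}$, where $a_0$ is as in Section~\ref{sec:hyper}. Let $R_j$ be the disjunction of the conjunctions of the members of $\cE_j$. The binary entropy of $p$ is at most $2\sqrt p$, so $|\cE_j|\le2^{2\sqrt{10\alpha}N}\le2^{t/2^h}$. Thus $K=\max\{64,8a_0\}$ works.

From now on, assume the proposition for $d$ with the constant $K$. Implicit constants may depend on $d$ and $K$.

\subsection{Turning variables into atoms}

Let $H\coloneqq\lfloor(\log t)/K\rfloor$, so that $t^{1/K}/2\le2^H\le\sqrt t$. A \emph{bundle} is a set of $2^Ht^d$ variables, split into blocks of size $t^d$ that are indexed by the leaves of the tree of height $H$. Let $V_v$ be the set of variables below $v$, let $\cX$ be the set of all inputs on the bundle, and put $w_v(X)\coloneqq|X\cap V_v|$.

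The \emph{dual} of a function $F$ of the variables $V_v$ is $X\mapsto\neg F(V_v\setminus X)$. It is obtained by swapping AND with OR and $0$ with $1$. Let $E_v^j$ be the dual of the threshold function for $|V_v|-j+1$ from part (i). Let $P_v^j$ be the dual of $R_{|V_v|-j+1}$ from part (ii), chosen independently for different $v$. We replace these functions by the constant $1$ for $j\le0$, and by $0$ for $j>|V_v|$. This is a test system with the constant $K$.

\begin{lemma}\label{lem:size}
Every simple function has a $\Pi_{d+1}$-formula of size at most $2^{7Kt}$.
\end{lemma}

\begin{proof}
Each $E_v^j$ is a conjunction of at most $2^{Kt}$ $\Sigma_d$-formulas of size at most $2^{Kt}$, and each $P_v^j$ is a conjunction of at most $2^{Kt/2^{h(v)}}$ such formulas. By distributivity, each disjunction in a simple function is a conjunction of at most $2^{5Kt}$ $\Sigma_d$-formulas of size at most $(2H+1)2^{Kt}$. There are $t^{O(1)}$ different functions $E_v^j$ and $P_v^j$, so only $t^{O(H)}=2^{o(t)}$ different disjunctions occur.
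\end{proof}

The \emph{type} of an input $X$ on the bundle consists of $|X|$ and the residues $w_v(X)\bmod M_{h(v)}$ at all non-root nodes $v$. The types form an atom $S$, where the type of $X$ has weight $|X|$. We now equip it with a gauge whose witnesses can be enforced by simple functions.

\begin{lemma}\label{lem:bundle}
There are constants $C$ and $q_0$, depending only on $d$ and $K$, such that the following holds for every integer $q$ with $q_0\le q\le H/2$. Put $\alpha\coloneqq2^{-q/2}$ and $\theta\coloneqq2^{-q}/D_q$. There are a $(\theta,\alpha)$-gauge on $S$ and a random simple function $\phi$ with the following property. If $Y$ has type $y$, and $Q$ is a witness for $y$ of cost $c$, then with probability at least $2^{-Cc2^H}$,
\begin{equation}\label{eq:enforce}
\phi(Y)=1,\quad\text{and every $X$ with $\phi(X)=1$ has its type in $Q$.}
\end{equation}
\end{lemma}

\begin{proof}
Let $\cN$ be the set of non-root nodes of height at least $q$. A \emph{seed} is a vector $\rho=(\rho_v)_{v\in\cN}$ of integers with $0\le\rho_v<M_{h(v)}$. Given a seed, define functions $f_v$ and $g_v$ as in Lemma~\ref{lem:merge}, starting at height $q$. That is, $f_v\coloneqq w_v$ at height $q$; the value $g_v$ is $f_v$ rounded down to the class of $\rho_v$ modulo $M_{h(v)}$; and above height $q$,
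\[
f_v\coloneqq\max\{g_{v_1}+g_{v_2},\ w_v-M_{h(v)-1}/2\}.
\]
Fix an input, and put $u_v\coloneqq f_v-g_v$ and $\sigma_v\coloneqq w_v-f_v$. Then $\sigma_v=0$ at height $q$, and
\begin{equation}\label{eq:slack}
\sigma_v=\min\{\sigma_{v_1}+u_{v_1}+\sigma_{v_2}+u_{v_2},\ M_{h(v)-1}/2\},\qquad u_v\equiv w_v-\sigma_v-\rho_v\pmod{M_{h(v)}},
\end{equation}
where the first relation holds above height $q$ and the second on $\cN$. So $\sigma\coloneqq\sigma_\rt$ is a function of the vector $u=(u_v)_{v\in\cN}$ alone. Working up the tree, we see that $\rho\mapsto u$ is a bijection of the set of seeds, and that this bijection depends only on the type of the input. In particular, $f_\rt$ depends only on the seed and the type.

\paragraph{The gauge.} Let $J\coloneqq\{-M_H,\dots,2^Ht^d\}$, which contains all values of $f_\rt$. Put
\[
Z\coloneqq\sum_ue^{-\theta\sigma(u)}\qquad\text{and}\qquad\pi(u)\coloneqq e^{-\theta\sigma(u)}/Z.
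\]
For a seed $\rho$ and $j\in J$, let $U_{\rho,j}$ be the set of types with $f_\rt\ge j$. Give it rate $e^{\theta j}/Z$ if $j=-M_H$, and rate $(e^{\theta j}-e^{\theta(j-1)})/Z$ otherwise. For a type $y$ and a fixed $\rho$, the sets $U_{\rho,j}\ni y$ have total rate
\[
e^{\theta f_\rt}/Z=e^{\theta w(y)}\pi(u).
\]
Summing over $\rho$ gives $e^{\theta w(y)}$, as Definition~\ref{def:gauge} requires.

Call a node $v$ \emph{bad} if $h(v)=q$ and $u_v<D_q$, or if $h(v)>q$ and $\sigma_v=M_{h(v)-1}/2$. Let $\cB=\cB(u)$ be the set of bad nodes with no bad proper ancestor, and define
\[
c(y,U_{\rho,j})\coloneqq\frac\alpha2+2^{-H}\sum_{v\in\cB}2^{h(v)}.
\]

\begin{claim}
The average of this cost under $\pi$ is at most $\alpha$.
\end{claim}

\begin{poc}
Let $h(v)=q$. If $u_v<D_q$, we may increase $u_v$ by $iD_q$ for any $0\le i<2^q$, since $2^qD_q\le M_q$. By~\eqref{eq:slack}, this increases $\sigma$ by at most $2^qD_q=1/\theta$. The resulting vectors are all different, so $v$ is bad with probability at most $e2^{-q}$.

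Now let $h\coloneqq h(v)>q$ and suppose that $v\in\cB$. Set $u_{v'}$ to zero at all proper descendants $v'\in\cN$ of $v$. Then $\sigma_v$ drops by $M_{h-1}/2$. So does $\sigma$, because no proper ancestor of $v$ was bad. By~\eqref{eq:product}, this map is at most $2^{\kappa2^h}$-to-one. Since $\theta M_{h-1}\ge4^h$, the probability that $v\in\cB$ is at most $2^{\kappa2^h}\exp(-4^h/2)\le4^{-h}$, provided $q_0$ is large.

There are $2^{H-h}$ nodes of height $h$. Hence the average cost is at most $\alpha/2+e2^{-q}+\sum_{h>q}4^{-h}\le\alpha$.
\end{poc}

\paragraph{The random function.} Take the tests $T_v$ from Lemma~\ref{lem:exact}. Independently and uniformly, choose a seed $\rho$, an index $j\in J$, and a set $\cB'$ of nodes of height at least $q$. Define tests $\tilde T_v$ from height $q$ upwards.
\begin{itemize}
\item If $h(v)=q$, let $\tilde T_v\coloneqq T_v$ for $v\in\cB'$, and $\tilde T_v\coloneqq P_v$ otherwise.
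\item If $h(v)>q$ and $v\in\cB'$, let $\tilde T_v^{\ell}\coloneqq T_v^{\ell+M_{h(v)-1}/2}$.
\item If $h(v)>q$ and $v\notin\cB'$, merge $\tilde T_{v_1}$ and $\tilde T_{v_2}$ by Lemma~\ref{lem:merge}, using $P_{v_1},P_{v_2}$, the residues $\rho_{v_1},\rho_{v_2}$, and the parameters $M_{h(v)-1}$ and $D_{h(v)-1}$.
\end{itemize}
In every case $\tilde T_v$ is sound for $f_v$. Its functions are simple, since each merge adds one function of a new height, except that height $q$ may occur twice. Let $\phi$ be $T_\rt^j$ or $\tilde T_\rt^j$, each with probability $1/2$. Note that $|J|=t^{O(1)}$, so $\log|J|\le2^{H/2}\le2^{H-q}$.

Suppose first that $Q=y^\uparrow$. Then~\eqref{eq:enforce} holds if $\phi=T_\rt^{|Y|}$ and the event in Lemma~\ref{lem:exact}(ii) occurs at the root. Indeed, by Lemma~\ref{lem:exact}(i), an input accepted by $\phi$ is then larger than $Y$ or has the same type. This has probability at least $2^{-\kappa2^H}/(2|J|)=2^{-O(2^H)}$.

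Suppose next that $Q=U_{\rho,j}$. Consider the event that all of the following occur: we choose this $\rho$ and $j$, and the second option for $\phi$; the set $\cB'$ equals the set $\cB$ determined by $y$ and $\rho$; all $P_v$ with $v\in\cN$ are accurate at $Y$; and the event in Lemma~\ref{lem:exact}(ii) occurs at every $v\in\cB$. As $\sum_{v\in\cN}\log M_{h(v)}=O(q2^{H-q})$ and $q2^{-q}=O(\alpha)$, its probability is at least
\[
2^{-O(q2^{H-q})}\prod_{v\in\cB}2^{-\kappa2^{h(v)}}\ge2^{-O(c2^H)}.
\]
On this event, soundness shows that every input accepted by $\phi$ has its type in $Q$.

It remains to check that $\phi(Y)=1$. We go up the tree through the nodes $v$ with no bad proper ancestor. If $v$ is bad, then $T_v$ reaches $w_v(Y)$, so $\tilde T_v$ reaches $f_v(Y)$. If $v$ has height $q$ and is not bad, then $\tilde T_v=P_v$ reaches $w_v(Y)-D_q\ge g_v(Y)$. If $v$ is higher and not bad, then Lemma~\ref{lem:merge}(ii) shows that $\tilde T_v$ reaches $g_{v_1}(Y)+g_{v_2}(Y)=f_v(Y)$. In particular, $\tilde T_\rt$ reaches $f_\rt(Y)\ge j$.
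\end{proof}

\subsection{The induction step}

We prove Proposition~\ref{prop:induction} for $d+1$, with a sufficiently large constant $K'$. Let $V$ be a set of $2^ht^{d+1}$ variables, where $2^{K'h}\le t$, and split it into $N=2^{h-H}t\ge\sqrt t$ bundles. Apply Lemma~\ref{lem:bundle} with $q=4h+q_1$, where $q_1\ge q_0$ is a fixed integer with $2^{-q_1/2}\le\alpha_0$. For large $K'$ and $t$ we have $q\le H/2$ and
\[
\alpha\le\min\{\alpha_0,4^{-h}\},\qquad(\alpha\theta)^{-4}=2^{O(h+1)}\le2^{K'(h+1)/4}\le2^{K'/4}t^{1/4}.
\]
Let $\Phi$ be the conjunction of independent copies of $\phi$, one for each bundle. By Lemma~\ref{lem:size}, it is a $\Pi_{d+1}$-formula of size at most $2^{K't}$.

The \emph{type} of an input on $V$ is the vector of its types on the bundles, a point of $\Omega=S^N$. Suppose that for each $Y\subseteq V$ we are given a certificate $Q_Y$ for its type, of cost at most $c$. By Lemma~\ref{lem:bundle}, with probability at least $2^{-Cc2^H}$, the formula $\Phi$ accepts $Y$ and accepts only inputs whose type lies in $Q_Y$. By a union bound over the $2^{|V|}$ inputs, there is a list of $\lceil|V|2^{Cc2^H}\rceil$ outcomes of $\Phi$ that contains such a formula $\Phi_Y$ for every $Y$.

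For (i), take $h=0$ and let $Q_Y$ use the witness $y_a^\uparrow$ on every bundle. Then $c2^H=t$, so the list has at most $2^{K't}$ members. The formula $\Phi_Y$ accepts only inputs of size at least $|Y|$. Hence the threshold function for $j$ is the disjunction of the distinct $\Phi_Y$ with $|Y|\ge j$.

For (ii), note that $\ln(2+\ln|\Omega|)=O(\log t)$, so Proposition~\ref{prop:certify} applies. For each outcome of the random set $\cG$, let $Q_Y$ be the certificate that it provides. Now
\[
c2^H=10\alpha N2^H\le10t/2^h,
\]
so the list has at most $2^{K't/2^h}$ members. Let $R_j$ be the disjunction of the distinct $\Phi_Y$ with $|Y|\ge j$. Then $R_j(Y)=1$ whenever $|Y|\ge j$. Given $X$, its type lies in $\cG$ with probability at least $1/2$. In that case $R_j(X)=1$ implies
\[
|X|\ge j-(\alpha\theta)^{-4}\ge j-2^{K'(h+1)}.
\]
This establishes Proposition~\ref{prop:induction}, and with it Theorem~\ref{thm:depth}. \qed

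\end{document}
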